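\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\tR}{\widetilde{\mathbb{R}}}
\newcommand{\hK}{\widehat{K}}

\begin{document}

\title{On finite covers of nontriangulable 6--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a closed aspherical 6--manifold none of whose finite covers can be triangulated. No such manifold exists in dimension five. In dimension six the usual mod 2 obstruction to triangulation always dies in a finite cover, and we replace it by an obstruction coming from the $Pin(2)$--equivariant $K$--theory of Seiberg--Witten Floer spectra.
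\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A topological manifold is \emph{triangulable} if it is homeomorphic to a simplicial complex. In dimensions at least five, Galewski--Stern \cite{GS} and Matumoto \cite{Mat} expressed this property in terms of the Rokhlin homomorphism $\mu\colon\Theta\to\Z_2$, where $\Theta$ is the homology cobordism group of integral homology 3--spheres and $\Z_2=\Z/2\Z$. They showed that a closed manifold is triangulable exactly when its Kirby--Siebenmann class $\Delta$ lifts through $\mu$. Manolescu \cite{Man} proved that an element with $\mu=1$ cannot have order two, and it follows that manifolds with $Sq^1\Delta\neq 0$ are not triangulable.

Davis, Fowler and Lafont \cite{DFL} combined this with hyperbolization to find nontriangulable closed aspherical manifolds in all dimensions $n\geq 6$. Their work leaves the question of whether a closed aspherical manifold must at least have a triangulable finite cover. It must if its fundamental group is good in the sense of Serre, since then every mod 2 cohomology class of positive degree dies in a finite cover. We show that in general the answer is negative, already in dimension six.

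\begin{thm}\label{t:main}
There is a closed, oriented, aspherical topological 6--manifold $N$ such that for no finite cover $N'\to N$ does $\Delta(N')$ lift to $H^4(N';\Theta)$. In particular, no finite cover of $N$ is triangulable.
\end{thm}

\begin{cor}\label{c:dim}
Let $n\geq 5$. A closed aspherical $n$--manifold with no triangulable finite cover exists if and only if $n\geq 6$.
\end{cor}

\begin{proof}
Every connected finite cover of $N\times T^{n-6}$ is finitely covered by a product $N'\times T^{n-6}$. A lift of the Kirby--Siebenmann class of this product would restrict to a lift of $\Delta(N')$. For a closed oriented 5--manifold $M$, Poincar\'e duality identifies $H^4(M;\Theta)\to H^4(M;\Z_2)$ with the surjection $H_1(M)\otimes\Theta\to H_1(M)\otimes\Z_2$, so $M$ is triangulable.
\end{proof}

\begin{rem}\label{r:six}
Dimension six has two special features, see Proposition~\ref{p:six}. The class $Sq^1\Delta$ of a closed 6--manifold always dies in a finite cover, so Theorem~\ref{t:main} cannot be detected by this class. Also, every orientable finite cover of an example must have positive first Betti number, so one cannot argue by arranging that there are no nontrivial finite covers. We do not consider dimension four, nor the question of whether nontriangulable closed aspherical 5--manifolds exist.
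\end{rem}

Our manifold contains a piece over which all finite covers are governed by the Baumslag--Solitar group $BS(1,3)$. A triangulation of such a cover would produce a homology sphere of finite order with $\mu=1$, but the order is not bounded in advance. The gauge theoretic input we need is therefore the following statement, which we prove in Section~\ref{sec:proofs}.

\begin{thm}\label{t:order}
If $Y$ is an integral homology 3--sphere with $\mu(Y)=1$, then $Y$ has infinite order in $\Theta$.
\end{thm}

For Seifert fibered homology spheres this follows from work of Saveliev \cite{Sav}, and further classes are treated by Lin, Ruberman and Saveliev \cite{LRS}. Our argument borrows two ideas. One is the self--duality of the middle tower in $Pin(2)$--equivariant homology, which underlies the invariant $\beta$ of \cite{Man}. The other is the evaluation of $K$--theory classes at $j\in Pin(2)$, due to Furuta \cite{Fur} and extended to Floer spectra in \cite{ManK}. We work with a quotient of $K$--theory which again has a self--dual middle class. In contrast with ordinary cohomology this class is not nilpotent, and so it carries information about all multiples of $Y$.

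\section{The Kirby--Siebenmann class}\label{sec:ks}

We recall some facts from \cite[Essay~IV]{KS}. The class $\Delta(M)\in H^4(M;\Z_2)$ is a characteristic class of the stable tangent bundle. If $B$ is a compact 6--manifold with a PL structure on its boundary, there is a relative class $\Delta(B,\partial B)\in H^4(B,\partial B;\Z_2)$. We use the following two properties.
\begin{itemize}
\item Suppose that $B$ lies in the interior of a 6--manifold $M$, and that the PL structure extends over $M-\operatorname{int}B$. Then $\Delta(M)$ is the image of $\Delta(B,\partial B)$ under excision.
\item Suppose that $B$ is a PL manifold. For every $u\in H^3(\partial B;\Z_2)$ there is another PL structure on $\partial B$ for which $\Delta(B,\partial B)$ is the coboundary of $u$.
\end{itemize}

\begin{thm}[Galewski--Stern \cite{GS}, Matumoto \cite{Mat}]\label{t:gs}
A closed topological manifold $M$ of dimension at least five is triangulable if and only if $\Delta(M)$ is in the image of $\mu_*\colon H^4(M;\Theta)\to H^4(M;\Z_2)$. \qed
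\end{thm}

The next statement justifies Remark~\ref{r:six}. It is not needed for the main theorems.

\begin{prop}\label{p:six}
Let $M$ be a closed, connected, oriented 6--manifold.
\begin{itemize}
\item The class $Sq^1\Delta(M)$ vanishes on a cover of degree at most two.
\item If $b_1(M)=0$, then the universal abelian cover of $M$ is triangulable.
\end{itemize}
\end{prop}

\begin{proof}
Like every symmetric bilinear form over $\Z_2$, the form $(x,y)\mapsto xy\Delta$ on $H^1(M;\Z_2)$ has a characteristic element $u$. Since $Sq^1$ vanishes on $H^5(M;\Z_2)$, for all $x$ we get $x\,Sq^1\Delta=x^2\Delta=xu\Delta$. Hence $Sq^1\Delta=u\Delta$, and this class dies in the cover defined by $u$.

Suppose now that $b_1(M)=0$. The integral Bockstein of $\Delta$ is Poincar\'e dual to an element of $H_1(M;\Z)$. By the principal ideal theorem \cite[Chapter~VI, \S7]{Neu}, the transfer of this element to the universal abelian cover is zero. On that cover $\Delta$ therefore lifts to $\Z$, hence to $\Theta$.
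\end{proof}

From now on let
\[
\pi=\langle a,b\mid bab^{-1}=a^3\rangle=\Z[\tfrac13]\rtimes\Z ,
\]
and let $C$ be the presentation 2--complex. It is aspherical, being the mapping torus of a degree three map of the circle. We have $H_1(C;\Z)=\Z\oplus\Z_2$ and $H_2(C;\Z)=0$, and the 2--cell represents the nonzero element $s\in H_2(C;\Z_2)$.

\begin{lem}\label{l:cycles}
Let $C'\to C$ be a connected finite cover. For any abelian coefficient group, all coefficients of a cellular 2--cycle of $C'$ have finite order.
\end{lem}

\begin{proof}
The group $\pi_1(C')$ is an extension of $\Z$ by a subgroup $D\subset\Z[\frac13]$, where a generator of $\Z$ acts as multiplication by $3^k$ for some $k\geq1$. The image of $D$ in $H_1(C';\Z)$ is killed by $3^k-1$, so $b_1(C')=1$. From $\chi(C')=0$ we get $b_2(C')=0$, that is, the integral boundary map $\partial$ on 2--chains is injective. Thus there is an integer matrix $\ell$ such that $\ell\circ\partial$ is multiplication by a nonzero integer. This integer annihilates every 2--cycle with arbitrary coefficients.
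\end{proof}

\begin{lem}\label{l:block}
There are a compact oriented topological 6--manifold $B\simeq C$ and a compact connected oriented PL 6--manifold $J$ with $\partial J=\partial B$, such that
\begin{itemize}
\item $\partial B$ is connected, and its inclusions into $B$ and $J$ induce isomorphisms on fundamental groups;
\item for the PL structure on $\partial B$ coming from $J$, the class $\Delta(B,\partial B)$ is Poincar\'e dual to $s\in H_2(B;\Z_2)$.
\end{itemize}
\end{lem}

\begin{proof}
Let $B$ be a regular neighbourhood of $C$ in $\R^6$. By general position $\partial B$ is connected and $\pi_1(\partial B)=\pi$. Since $H^4(B;\Z_2)=0$, the dual of $s$ is the coboundary of some $u\in H^3(\partial B;\Z_2)$. Equip $\partial B$ with the corresponding PL structure. In dimension five every PL structure can be smoothed.

Consider the map $\partial B\to C$. Its Stiefel--Whitney and Pontryagin numbers do not depend on the smooth structure, by the topological invariance of Stiefel--Whitney and rational Pontryagin classes. They vanish for the original structure, which bounds $B$. As all torsion in $H_*(C;\Z)$ has order two, these numbers determine the oriented bordism class \cite[\S17]{CF}. So $\partial B$, with its new structure, bounds a smooth connected oriented manifold $J$ over $C$. The map $\pi_1(J)\to\pi$ is a surjection of finitely presented groups, and surgeries on finitely many circles in the interior of $J$ make it an isomorphism.
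\end{proof}

\section{Aspherical manifolds}\label{sec:asph}

We use Gromov's oriented hyperbolization, as described by Davis and Januszkiewicz \cite[\S1 and \S4c]{DJ}. It is given by a compact oriented 6--manifold with corners $V$, together with a face preserving map to the 6--simplex $\tau$. For a simplicial complex $Q$ with a nondegenerate simplicial map to $\tau$, put $h(Q)=V\times_\tau Q$, and let $f\colon h(Q)\to Q$ be the projection. The preimage of a 6--simplex is a copy of $V$, which we call a \emph{piece}. The construction has the following properties.
\begin{itemize}
\item[(H1)] Every component of $h(Q)$ is aspherical. This is proved in \cite{DJ} for finite complexes, and follows for infinite ones by the compactness of spheres.
\item[(H2)] Links are preserved, simplex by simplex. Over the part of $Q$ which is an oriented PL 6--manifold, $h(Q)$ is an oriented PL 6--manifold.
\item[(H3)] The preimage of every closed simplex is a nonempty connected manifold of the same dimension. In particular, the preimage of a vertex is one point.
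\end{itemize}
Property (H3) is seen from the inductive definition of $V=V^6$. Here $V^1$ is an interval, $\partial V^{k+1}$ is the hyperbolization by $V^k$ of the barycentrically subdivided boundary of the $(k+1)$--simplex, and $V^{k+1}$ is a quotient of $\partial V^{k+1}\times[-1,1]$.

The next construction is a variant of relative hyperbolization \cite{DJW}. The boundary of $B$ is not aspherical, so we give the details.

\begin{prop}\label{p:A}
There are a compact, connected, oriented, aspherical topological 6--manifold $A$ with PL boundary, and a map $\rho\colon A\to C$ sending $\partial A$ to the vertex of $C$, such that
\begin{itemize}
\item[(a)] $\rho_*\colon\pi_1(A)\to\pi$ is onto, and its kernel is normally generated by loops in $\partial A$;
\item[(b)] $\rho_*$ sends the Poincar\'e dual of $\Delta(A)$, an element of $H_2(A,\partial A;\Z_2)$, to $s$.
\end{itemize}
\end{prop}

\begin{proof}
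Take $B$ and $J$ from Lemma~\ref{l:block}. Triangulate $J$, add the cone on $\partial J$ with cone point $v$, and let $Q$ be the barycentric subdivision, with its canonical map to $\tau$. The point of $h(Q)$ over $v$, also denoted by $v$, has a neighbourhood which is a PL cone on $\partial J$. Replace a small such cone by $B$. The result is a closed oriented topological manifold $N_0$, and it is PL outside the interior of $B$.

Call the complement of an open boundary collar in a piece the \emph{core} of that piece. We may assume that the cores are disjoint from $B$. Let $A$ be the complement in $N_0$ of the interiors of all cores. Its boundary is PL, and has one component for each core.

By Lemma~\ref{l:block} we have $\pi_1(N_0)=\pi_1(h(Q)-v)$. The space $h(Q)-v$ is covered by the pieces, and $Q-v$ is covered by the 6--simplices, in both cases with $v$ removed. By (H3) these two covers have the same nerve, and all nonempty intersections are connected. By van Kampen's theorem, killing the fundamental groups of the members of such a cover leaves the fundamental group of the nerve. Therefore $f$ induces a surjection
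\[
\pi_1(N_0)\to\pi_1(Q-v)=\pi_1(J)=\pi
\]
whose kernel is normally generated by loops in the cores. By (H2) it restricts to the given isomorphism on $\pi_1(B)$. Killing the loops of $\partial A$ in $\pi_1(A)$ gives the same group as killing the loops of the cores in $\pi_1(N_0)$. Since $C$ is aspherical, we obtain a map $\rho$ which sends $\partial A$ to the vertex, satisfies (a), and restricts to the given homotopy equivalence on $B$. As $A-\operatorname{int}B$ is PL, the dual of $\Delta(A)$ is the image of $s\in H_2(B;\Z_2)$. This proves (b).

It remains to show that $A$ is aspherical. Let $\widetilde Q$ be obtained from the universal cover of $J$ by coning off its connected boundary, with the triangulation lifted from $Q$. Away from the cone point, $h(\widetilde Q)\to h(Q)$ is a regular cover with group $\pi$. The corresponding cover $\widetilde A$ of $A$ is obtained from $h(\widetilde Q)$ by deleting the interiors of the cores and replacing a cone neighbourhood of the cone point by the universal cover $\widetilde B$. Both the cone and $\widetilde B$ are contractible, so the replacement does not change the homotopy type. Collapsing the collars, we see that $\widetilde A\simeq h(\widetilde Q^{(5)})$, where $\widetilde Q^{(5)}$ is the 5--skeleton. This space is aspherical by (H1).
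\end{proof}

\begin{prop}\label{p:N}
The manifold $A$ embeds in a closed, oriented, aspherical topological 6--manifold $N$ in such a way that the restriction to $A$ of any finite cover of $N$ is the pull--back by $\rho$ of a finite cover of $C$.
\end{prop}

\begin{proof}
Higman's group is infinite and has no nontrivial finite quotient \cite{Hig}, and it is the fundamental group of a finite aspherical 2--complex \cite{DV}. Let $H$ be a regular neighbourhood of this complex in $\R^6$, and fix a circle $\gamma\subset\partial H$ which is essential in $H$.

Choose disjoint circles $\gamma_1,\ldots,\gamma_k\subset\partial A$, essential in $A$, which normally generate $\ker\rho_*$. For each $i$, glue a copy of $H$ to $A$ by an orientation reversing PL identification of the tubular neighbourhoods $S^1\times D^4$ of $\gamma$ and $\gamma_i$ in the two boundaries. Fundamental groups of compact aspherical manifolds are torsion free, so all these circles are $\pi_1$--injective. Consequently the resulting oriented manifold $A^+$ is aspherical, and its boundary is PL.

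By the reflection group trick of Davis \cite[\S11.1]{Dav}, a compact oriented aspherical manifold with PL boundary embeds in a closed oriented aspherical manifold of the same dimension. Let $N\supset A^+$ be such a manifold. The monodromy of a finite cover of $N$ is trivial on each copy of $H$, hence on each $\gamma_i$. Its restriction to $\pi_1(A)$ therefore factors through $\rho_*$.
\end{proof}

\section{Equivariant $K$--theory}\label{sec:K}

Consider the groups of unit quaternions
\[
T=S^1\ \subset\ G=Pin(2)=T\cup jT\ \subset\ \Gamma=SU(2).
\]
Let $\HH$ be the standard representation of $\Gamma$, and let $\tR$ be the real sign representation of $G/T$. With $t=[\HH]$ and $w=1-[\tR\otimes\C]$, the complex representation rings are
\[
R(\Gamma)=\Z[t],\qquad R(G)=\Z[t,w]/(tw,\,w^2-2w),\qquad R(T)=\Z[x^{\pm1}].
\]
Restriction to $T$ sends $t$ to $x+x^{-1}$ and $w$ to $0$.

We work with genuine equivariant spectra \cite{LMS}, and write $D$ for the Spanier--Whitehead dual. Let $K$ denote equivariant complex $K$--theory. It is a commutative ring spectrum \cite{Joa}, and its fixed point spectra are algebras over the nonequivariant spectrum $KU$. Using Bott periodicity, we read all degrees modulo 2. For a complex representation $W$, or an even dimensional spin representation, there is a Thom equivalence of $K$--modules $K\wedge S^W\simeq K$, see \cite{Ati}. Under it the inclusion $S^0\to S^W$ becomes multiplication by $2-t$ for $W=\HH$, and by $w$ for $W=2\tR$.

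Define the $\Gamma$--equivariant $K$--module $E$ by the cofibre sequence
\[
K\xrightarrow{\ t\ }K\longrightarrow E\xrightarrow{\ \partial\ }\Sigma K .
\]
Then $\pi_0^\Gamma E=\Z$ and $\pi_1^\Gamma E=0$, so $E^\Gamma\simeq KU$. Similarly
\[
\pi_0^TE=\Z[x]/(x^2+1),\qquad \pi_1^TE=0,
\]
and the underlying nonequivariant spectrum of $E$ is $KU/2$. The following argument is standard, cf.\ \cite{Str}.

\begin{lem}\label{l:prod}
There is a $K$--module map $E\wedge_KE\to E$ for which $K\to E$ is a two--sided unit.
\end{lem}

\begin{proof}
Since $\pi_1^\Gamma E=0$, a $K$--module endomorphism of $E$ is determined by its composite with $K\to E$. In particular $t$ acts on $E$ as zero. Now $E\wedge_KE$ is the cofibre of this action, so the unit map $E\wedge_KK\to E\wedge_KE$ has a retraction. The composite of this retraction with the other unit map is an endomorphism of $E$ which agrees with the identity on $K$, hence it is the identity.
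\end{proof}

Fix such a product; we will not need it to be associative or commutative. For a $G$--spectrum $Z$ write $E_k(Z)=\pi_k^G(E\wedge Z)$. We get natural $R(G)$--bilinear products $E_k(Z)\times E_l(Z')\to E_{k+l}(Z\wedge Z')$, compatible with restriction to $T$. Note that
\begin{equation}\label{e:point}
E_0(S^0)=R(G)/t=\Z\oplus\Z w,\qquad \partial\colon E_1(S^0)\xrightarrow{\ \cong\ }\ker t=\Z w .
\end{equation}

Next we localize. Put $\hK=K\wedge S^{\infty\tR}=K[w^{-1}]$. Then $\pi_1^G\hK=0$ and $\pi_0^G\hK=\Z[\frac12]$, where $R(G)\to\Z[\frac12]$ is the trace at $j$, given by $t\mapsto0$ and $w\mapsto 2$. It follows that $L=E_*(S^{\infty\tR})$ is a free $\Z[\frac12]$--module on $1$ and on the odd element $\epsilon$ with $\partial\epsilon=1$. The product on $L$ is unital and bilinear, so
\[
L=\Z[\tfrac12][\epsilon]/(\epsilon^2-c)\qquad\text{for some } c\in\Z[\tfrac12].
\]

\begin{defn}
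A \emph{marking} of a finite $G$--spectrum $Z$ is an equivalence of $\hK$--modules $\hK\wedge Z\simeq\hK$. If $Z$ is marked, the image in $L$ of a class in $E_*(Z)$ is called its \emph{value}. A class in $E_*(Z)$ is \emph{pure} if its restriction to $\pi_*^T(E\wedge Z)$ has finite order.
\end{defn}

Markings pass to smash products and to duals. The value of a product is the product of the values, and maps which respect the markings preserve values. (Signs will play no role.) Purity is preserved by maps of $G$--spectra and by multiplication with arbitrary classes. The inclusions of $S^0$ into $S^{\tR}$ and $S^{\HH}$ become equivalences after smashing with $\hK$, and we use them to mark the spheres $S^{k\tR+m\HH}$ for all $k,m\in\Z$. Let $\nu$ denote the 2--adic valuation.

\begin{lem}\label{l:values}
\begin{itemize}
\item[(a)] The value of a pure class in $E_0(S^{2l\tR+m\HH})$ lies in $2^{1-l-m}\Z$.
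\item[(b)] The pure classes in $E_1(S^{\tR})$ form a cyclic group, generated by a class of value $2\epsilon$.
\item[(c)] We have $c\neq0$ and $\nu(c)\leq-1$.
\end{itemize}
\end{lem}

\begin{proof}
Since $\pi_*^TE$ is torsion free, a class on one of these spheres is pure exactly when its restriction to $T$ vanishes.

By \eqref{e:point}, a class in $E_0(S^{2l\tR+m\HH})$ is the product of the Thom class with some $\alpha+\alpha'w$, where $\alpha,\alpha'\in\Z$. Its value is $2^{-l-m}(\alpha+2\alpha')$, and its restriction to $T$ is $\alpha$ times the Thom class. This proves (a).

The cofibre sequence $G/T_+\to S^0\to S^{\tR}$ gives the exact sequence
\[
E_1(S^0)\longrightarrow E_1(S^{\tR})\xrightarrow{\ \mathrm{res}\ }\pi_0^TE\xrightarrow{\ \mathrm{ind}\ }E_0(S^0),
\]
in which the last map is induction of representations, reduced modulo $t$. Part (b) follows from this sequence and \eqref{e:point}.

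The character $x$ induces to $\HH$, which is zero in $R(G)/t$. So there is $u\in E_1(S^{\tR})$ restricting to $x$. Then $u^2\in E_0(S^{2\tR})$ restricts to $\pm x^2=\mp1$. By the computation for (a), its value is half of an odd integer. On the other hand, the value of $u$ is $r\epsilon$, where $r$ is the image of $\partial u\in\pi_0^G(K\wedge S^{\tR})$ in $\Z[\frac12]$. The group $\pi_0^G(K\wedge S^{\tR})$ is a quotient of $R(G)$, because $\pi_{-1}^TK=0$. Hence $r$ is an integer. From $\nu(r^2c)=-1$ we get (c).
\end{proof}

The last ingredient is a duality statement. It depends on the following known fact, cf.\ \cite[\S8]{MNN}, whose short proof we include.

\begin{lem}\label{l:thick}
For every finite $\Gamma$--spectrum $M$, the module $K\wedge M$ lies in the thick subcategory of $K$--modules generated by $K$.
\end{lem}

\begin{proof}
The projective bundle theorem \cite{Seg} for $\Gamma/T=\C P^1$ gives, after dualizing, $K\wedge\Gamma/T_+\simeq K\vee K$. Therefore $K\wedge M$ is a retract of $\Gamma_+\wedge_T(K\wedge M)$. Every $T$--orbit is either a point or the unit circle in a complex character. By the Thom equivalence, the $T$--equivariant module $K\wedge M$ thus lies in the thick subcategory generated by $K$. Since $\Gamma_+\wedge_TK\simeq K\vee K$, induction to $\Gamma$ finishes the proof.
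\end{proof}

Call a finite $G$--spectrum $X$ \emph{admissible} if it is equipped with a map $S^0\to X$ whose cofibre is built from finitely many free $G$--cells. Free cells become contractible after smashing with $S^{\infty\tR}$, so this map marks $X$.

\begin{prop}\label{p:dual}
If $X$ is admissible, there are pure classes $\xi\in E_1(X)$ and $\eta\in E_0(DX\wedge S^{\tR})$ whose values $r\epsilon$ and $r'$ satisfy $rr'=\pm2$.
\end{prop}

\begin{proof}
The spectra $X$ and $DX$ differ from $S^0$ by finitely many free cells, and $KU/2$ has finite homotopy groups. Since $\pi_1^TE=0$, the groups $\pi_1^T(E\wedge X)$ and $\pi_{-1}^T(E\wedge DX)$ are finite. So all classes in $E_1(X)$ and $E_0(DX\wedge S^{\tR})$ are pure.

For a dualizable $\Gamma$--equivariant $K$--module $P$ with dual $P^\vee$, put $F(P)=(E\wedge_KP)^\Gamma$. The product of Lemma~\ref{l:prod} and evaluation define a pairing
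\[
F(P)\wedge_{KU}F(P^\vee)\to E^\Gamma\simeq KU .
\]
Its adjoint, from $F(P^\vee)$ to the $KU$--dual of $F(P)$, is a natural transformation of exact functors of $P$. It is an equivalence for $P=K$, because the product is unital. By Lemma~\ref{l:thick} it is an equivalence for $P=K\wedge M$, where $M$ is any finite $\Gamma$--spectrum, and the homotopy groups of $F(P)$ are finitely generated. The universal coefficient theorem for $KU$--modules now shows that
\begin{equation}\label{e:onto}
\pi_{-1}^\Gamma(E\wedge DM)\longrightarrow\operatorname{Hom}\bigl(\pi_1^\Gamma(E\wedge M),\Z\bigr)
\end{equation}
is onto.

Let $M$ be the $\Gamma$--spectrum coinduced from $X$. Then $DM=\Gamma_+\wedge_GDX$ and $\pi_1^\Gamma(E\wedge M)=E_1(X)$. This group has positive rank, since $E_1(X)[w^{-1}]=\Z[\frac12]\epsilon$. By \eqref{e:onto} there are $\xi\in E_1(X)$ and $\eta\in\pi_{-1}^\Gamma(E\wedge DM)$ which pair to $1$.

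To identify $\eta$, let $\lambda$ be the tangent representation of $G$ at the base point of $\Gamma/G$. The sum $\lambda\oplus\tR\oplus\R$ is the conjugation representation on the quaternions, which is spin. Using also the Thom equivalence for $2\tR$, we get $K\wedge S^\lambda\simeq K\wedge S^{\tR-1}$. The Wirthm\"uller isomorphism \cite[II.6]{LMS} therefore reads
\begin{equation}\label{e:wirth}
\pi_k^\Gamma(\Gamma_+\wedge_GZ)\cong\pi_k^G(Z\wedge S^\lambda)\cong\pi_{k+1}^G(Z\wedge S^{\tR}),
\end{equation}
naturally in the $G$--equivariant $K$--module $Z$. Taking $Z=E\wedge DX$, we regard $\eta$ as an element of $E_0(DX\wedge S^{\tR})$.

Multiplication by $\xi$, followed by evaluation $X\wedge DX\to S^0$, is a map $\Sigma(E\wedge DX)\to E$ of $G$--equivariant $K$--modules. Pairing with $\xi$ is obtained by inducing this map to $\Gamma$ and composing with the counit $\Gamma_+\wedge_GE\to E$. By the naturality of \eqref{e:wirth}, the pairing of $\xi$ and $\eta$ is thus the image of the product $\xi\eta\in E_1(S^{\tR})$ under a homomorphism $E_1(S^{\tR})\to\Z$. As this image is $1$, the class $\xi\eta$ is not a proper multiple of another class. It is pure, so by Lemma~\ref{l:values}(b) its value $rr'\epsilon$ equals $\pm2\epsilon$.
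\end{proof}

\section{Torsion in $\Theta$ and triangulations of covers}\label{sec:proofs}

We recall what is needed about the Seiberg--Witten Floer spectrum. To an integral homology sphere $Y$, with auxiliary choices, Manolescu \cite{Man} associates a pointed finite $G$--complex $I$ and a formal desuspension
\[
SWF(Y)=\Sigma^{-d\tR}\,\Sigma^{-\theta\HH}I,\qquad \theta\in\tfrac12\Z,\quad 2\theta\equiv\mu(Y)\pmod 2 .
\]
The fixed set $I^T$ is $G$--homotopy equivalent to $S^{d\tR}$, and $G$ acts freely on its complement. Thus $X=\Sigma^{-d\tR}I$ is admissible.

A stable map between spectra of this kind is \emph{local} if, after suspension by copies of $\tR$ and $\HH$, it is represented by a $G$--map of spaces which restricts to a $G$--homotopy equivalence on $T$--fixed sets. Two spectra are \emph{locally equivalent} if there are local maps in both directions. The local equivalence class of $SWF(Y)$ is a homology cobordism invariant, it takes connected sums to smash products, and $SWF(S^3)=S^0$; see \cite{Man} and \cite{Sto1, Sto2}. A local map is a based homotopy equivalence on $G$--fixed sets, which are homotopy equivalent to $S^0$. Hence local maps respect our markings, and so do their duals.

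\begin{proof}[Proof of Theorem~\ref{t:order}]
Suppose that $\mu(Y)=1$ and that $nY=0$ in $\Theta$ for some $n>0$. Then $n$ is even, $\theta\in\frac12+\Z$, and $m=n\theta$ is an integer. By the facts just recalled, there are local maps
\[
\varphi\colon X^{\wedge n}\to S^{m\HH},\qquad \psi\colon S^{m\HH}\to X^{\wedge n}.
\]
Take $\xi$ and $\eta$ from Proposition~\ref{p:dual}, and put $p=\nu(r)$ and $q=\nu(r')$. These are integers with
\begin{equation}\label{e:sum}
p+q=1 .
\end{equation}
Form the $n$--fold external products of $\xi$ and of $\eta$, with any bracketing.

The class $\varphi_*(\xi^n)\in E_0(S^{m\HH})$ is pure, and its value is $\pm r^nc^{n/2}$. Parts (c) and (a) of Lemma~\ref{l:values} give
\[
np-\tfrac n2\ \geq\ \nu(r^nc^{n/2})\ \geq\ 1-n\theta .
\]
Therefore $p+\theta>\frac12$. Since $p+\theta\in\frac12+\Z$, we get $p+\theta\geq\frac32$.

Similarly, the class $(D\psi)_*(\eta^n)\in E_0(S^{n\tR-m\HH})$ is pure, and its value is $\pm(r')^n$. Lemma~\ref{l:values}(a) gives
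\[
nq\ \geq\ 1-\tfrac n2+n\theta .
\]
Therefore $q-\theta>-\frac12$, and so $q-\theta\geq\frac12$. Adding the two conclusions yields $p+q\geq2$, which contradicts \eqref{e:sum}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $N$ be the manifold of Proposition~\ref{p:N}, and suppose that $\Delta(N')$ lifts to $H^4(N';\Theta)$ for a finite cover $N'\to N$. Let $A'\subset N'$ be a component of the preimage of $A$. It is the pull--back of a connected finite cover $C'\to C$, so $\rho$ lifts to a map $\rho'\colon A'\to C'$ which sends $\partial A'$ to the 0--skeleton $C'_0$.

By restriction, $\Delta(A')$ lifts to $H^4(A';\Theta)$. Since $A'$ is oriented, the Poincar\'e dual of $\Delta(A')$ is the reduction of a class in $H_2(A',\partial A';\Theta)$. Let
\[
z\in H_2(C',C'_0;\Theta)=H_2(C';\Theta)
\]
be the image of this class under $\rho'$. As $C'$ is 2--dimensional, $z$ is simply a cellular 2--cycle.

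The dual of $\Delta(A')$ is the transfer of the dual of $\Delta(A)$. By Proposition~\ref{p:A}(b) and the naturality of the transfer, $\mu_*(z)$ is the transfer of $s$, that is, the sum of all 2--cells of $C'$. So every coefficient of $z$ has Rokhlin invariant one. By Lemma~\ref{l:cycles} these coefficients have finite order in $\Theta$, which contradicts Theorem~\ref{t:order}. Hence $\Delta(N')$ does not lift, and by Theorem~\ref{t:gs} the manifold $N'$ is not triangulable.
\end{proof}

\end{document}
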